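\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{latexsym,amsmath,amssymb}

\def\K{{\mathbb K}}
\def\Ex{{\mathbb E}}
\def\eps{\varepsilon}
\def\F{{\cal F}}
\def\M{{\cal M}}
\def\T{{\cal T}}
\def\W{{\cal W}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dir}{Dir}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{Heights and distinct distances from three points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any three noncollinear points in the plane determine
$\Omega(n^{3/5-\eps})$ distinct distances to any $n$ other points, with a constant
that depends only on $\eps>0$. The previous exponents were $6/11$, due to Sharir and
Solymosi, and $7/12$, due to Solymosi and Zahl. For algebraic points of arbitrary
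degree, whose logarithmic heights are at most a small power of $n$, we obtain
$\Omega(n^{2/3-\eps})$.
\end{abstract}

\section{Introduction}

Erd\H os, Lov\'asz, and Vesztergombi~\cite{ELV} asked how few distinct distances there
can be between three points $p_1,p_2,p_3$ and a set $P$ of $n$ other points in the plane.
Elekes and Szab\'o~\cite{ESz} showed that a collinear triple can have only $O(\sqrt n)$,
whereas a noncollinear triple has $\Omega(n^{0.502})$. Sharir and Solymosi~\cite{SS}
raised the exponent to $6/11$, and Solymosi and Zahl~\cite{SZ} to $7/12$, the best value
that we know of in the literature. For rational points, Makhul et al.~\cite{MRSW} gave
bounds that are conditional on the uniformity conjecture for rational points on curves.

Here we raise the exponent to $3/5-\eps$ (Theorem~\ref{thm:main}). The bound holds for
every noncollinear triple, whether its coordinates are rational, algebraic, or
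transcendental, and the constant does not depend on the triple. For a fixed algebraic
triple and algebraic points of moderate height, we reach $2/3-\eps$
(Theorem~\ref{thm:mod}).

\paragraph{The setting and the method.}
The three squared distances of a point satisfy a quadratic equation, so this is a case of
the Elekes--Szab\'o problem of counting the zeros of a polynomial on a
$\kappa\times\kappa\times\kappa$ grid. The exponents $6/11$ and $7/12$ correspond to the
general bounds $O(\kappa^{11/6})$ of Raz, Sharir, and de Zeeuw~\cite{RSZ} and
$O(\kappa^{12/7})$ of~\cite{SZ}. These arguments count the pairs $q,q'\in P$ that are
equidistant from $p_3$ by means of an incidence theorem.

We study the same pairs, but arithmetically. We move the configuration into a number
field. By the product formula, the squared distances of $q$ and $q'$ from $p_2$ tend to be
close at some absolute values of the field. Such a \emph{collision} has one of two
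causes. It is \emph{direct} if $q'$ is close to $q$, and then the distances from $p_1$
collide too. It is \emph{reflected} if $q'$ is close to the mirror image of $q$ in the line
$p_2p_3$. For a configuration with $\kappa$ distances and more than $\kappa^{5/3+\eps}$
points, the proof has three steps.
\begin{enumerate}
\item[(a)] There are many collisions at fine scales. Otherwise the distribution of a part of
$P$ would be almost invariant under the reflections in the sides of the triangle, hence
under a translation.
\item[(b)] Direct and reflected collisions are equally frequent, in a very strong sense.
The correlations between these two signs form an array that is positive semidefinite in one
pair of indices and, by the positivity of the N\'eron--Tate height, essentially negative
semidefinite in the other. Summing over copies of $K_{3,3}$ shows that the array is small.
\item[(c)] A reflected collision is rigid: the two distances from $p_1$ nearly determine
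both points. With (a) and (b), this produces a denser subconfiguration, which is impossible
if we started with a densest one.
\end{enumerate}

The use of the product formula in distance problems, with nested partitions at all places
of a number field and an extremal choice of configuration, comes from OpenAI's papers on
pinned and unit distances~\cite{OA1,OA2}. Step (a) uses the energy method of Favre and
Rivera-Letelier~\cite{FRL}. Proposition~\ref{prop:hodge} is a variant of the
height--discrepancy inequality of Baker and Petsche~\cite{BP}, which builds on work of
Elkies and of Hindry and Silverman.

\section{Distances from three points to an arbitrary set} \label{sec:main}

Let $X,Y,Z$ be the squared distances from the noncollinear points $p_1,p_2,p_3$, regarded
as polynomials on the plane. For a finite set $P$ put
$$
A=X(P),\quad B=Y(P),\quad C=Z(P),\quad N=|A|+|B|,\quad \kappa=N+|C| .
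$$
Our aim is the bound $|P|=O(\kappa^{5/3+\eps})$.

\subsection{Heights, and an extremal configuration}

Let $\sigma_i$ be the reflection in the side of the triangle opposite $p_i$. (Sides and
altitudes are full lines.) The sides are neither concurrent nor parallel, so
$(\sigma_1\sigma_2\sigma_3)^2$ is a nonzero translation. Its conjugate by $\sigma_i$ is the
translation by a vector $\tau_i$. The three vectors $\tau_i$ have the same length, and the
angle between two of them is twice the angle between the corresponding sides. In particular
they are distinct and span the plane. Let $\T$ consist of the nonzero vectors among the
$\tau_i$ and the $\tau_i+\tau_j$, $i<j$. Translation by a vector of $\T$ is a product of
at most $16$ of the reflections $\sigma_i$.

We may take $p_3=(0,0)$ and $p_1=(1,0)$. Noncollinearity, distinctness of the points, and
equalities of distances are polynomial conditions over $\mathbb Q$. By Tarski's transfer
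principle we may therefore assume that all coordinates are real algebraic numbers.
Call $P$ \emph{reduced} if it lies in one open face of the arrangement of the sides, and
avoids the altitudes and the lines through $p_2$ orthogonal to the vectors of $\T$.
A line contains $O(\kappa)$ points of $P$, so it suffices to treat reduced sets. A point of
a reduced set is determined by any two of its values $X,Y,Z$.

The \emph{isotropic coordinates} of a vector $(x,y)$ are $x\pm y\sqrt{-1}$. Let $\K$ be a
number field containing the finitely many algebraic numbers that occur in the argument for a
given $P$. For a place $v$ of $\K$, let $|\cdot|_v$ extend the usual real or $p$-adic
absolute value, and write
$$
\int f_v\,dv=\sum_v\frac{[\K_v:{\mathbb Q}_v]}{[\K:{\mathbb Q}]}\,f_v,\qquad
\hgt(x_1,\dots,x_r)=\int\log^+\max_i|x_i|_v\,dv .
$$
The places over any one place of $\mathbb Q$ have total weight $1$. The product formula says
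that $\int\log|x|_v\,dv=0$ for $x\ne0$. We use the standard fact that an isolated complex
solution of a polynomial system of bounded size and degree has height $O(1+H)$, where $H$ is
the height of the coefficients (this follows from the arithmetic B\'ezout
theorem~\cite{BGS}). Put $h(q)=1+\hgt(q,p_2)$. Most of the work concerns points of
comparable heights.

\begin{proposition} \label{prop:level}
Let $0<\eps<1$. If $P$ is reduced, and $h\le h(q)\le 2h$ for some $h\ge1$ and all $q\in P$, then
$$
\Psi(P):=\frac{|P|^3}{(N|C|)^{2+\eps}\,(N+|C|)}
$$
is bounded by a constant that depends only on $\eps$.
\end{proposition}

Suppose that this fails along a sequence of triangles and sets $P$, so that $n=|P|\to\infty$.
All limits are taken along a fixed nonprincipal ultrafilter. We write $f\lesssim g$ if
$f\le n^{o(1)}g$, uniformly over the objects in the configuration, and $f\approx g$ if
$f\lesssim g\lesssim f$. A quantity is \emph{negligible} if its absolute value is at most
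$n^{-\eta}$ for some fixed $\eta>0$. The ultrafilter only serves to ensure that a nonnegative
quantity is either negligible or $\gtrsim1$. The parameters $\gamma,\delta,j$ below are fixed,
but there is no bound on $h$ or on the degree of $\K$.

Replace $P$ by a subset that maximizes $\Psi$. Classify its points dyadically by the numbers of
points on their three circles about $p_1,p_2,p_3$, and keep the largest class. Then repeatedly
delete the points of any circle that has less than one sixth of the average number that circles
with the same center had in this class. Half of the class survives. We have lost only
logarithmic factors, so we may assume that
\begin{equation} \label{eq:ext}
\Psi(P')\lesssim\Psi(P)\quad\text{for all nonempty } P'\subseteq P,
\end{equation}
and that every occupied circle about $p_1$, $p_2$, $p_3$ contains $\approx n/|A|$, $n/|B|$, $n/|C|$
points, respectively. Since $\Psi(P)\gtrsim1$ and $n\le N|C|$,
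\begin{equation} \label{eq:dense}
N^2|C|^2(N+|C|)\lesssim n^{3-\eps},\qquad\text{and hence}\qquad
N|C|(N+|C|)\lesssim n^{2-2\eps/3}.
\end{equation}

An \emph{edge} is an ordered pair $\xi=(q,q')$ of distinct points of $P$ with $Z(q)=Z(q')$. We
always denote this common value by $c$, the $X$-values by $a\ne a'$, and the $Y$-values by
$b\ne b'$. The number of edges is $Q\approx n^2/|C|$. Put
$$
K_A=Q/|A|^2,\qquad K_B=Q/|B|^2;\qquad\text{then}\quad K_A,K_B\gtrsim n^{2\eps/3}.
$$

\subsection{Cells and collisions}

The \emph{depth} of two numbers at $v$ is $d_v(x,y)=-\log|x-y|_v$; for two points we take the
smaller of the depths of their coordinates. A \emph{mark} is a pair $\omega=(v,t)$ with $t>0$.
The set $\Omega$ of marks carries the measure $dv\,dt/h$, and $|S|$ denotes the measure of a set
$S\subseteq\Omega^j$.

The \emph{$\omega$-cells} of $A$ are the connected components of the graph on $A$ in which $x,y$
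are adjacent when $d_v(x,y)>t$. We write $x\sim_\omega y$ if $x,y$ lie in one cell. Cells are
refined as $t$ grows. Put $\ell_v=\log n$ if $v$ is archimedean or lies over $2$, and $\ell_v=0$
otherwise. Then $x\sim_\omega y$ implies $d_v(x,y)>t-\ell_v$. As $\hgt(x-y)=O(h)$,
\begin{equation} \label{eq:pair}
|\{\omega: x\sim_\omega y\}|\lesssim1\qquad(x\ne y).
\end{equation}
For $W=(\omega_1,\dots,\omega_j)$, the \emph{$W$-cell} $A_W(x)$ is the intersection of the
$\omega_i$-cells of $x$. By (\ref{eq:pair}) and Markov's inequality, for $A'\subseteq A$ and $s\ge2$,
\begin{equation} \label{eq:cell}
|\{W\in\Omega^j: |A_W(x)\cap A'|\ge s\}|\lesssim|A'|/s .
\end{equation}
The same definitions and bounds apply to $B$ and $C$.

To measure how degenerate a point $q\in P$ is at $v$, put
$m_v(q)=\ell_v+\sum_f\big|\log|f|_v\big|$, where $f$ runs over the following nonzero numbers:
the lengths of the sides and altitudes, the isotropic coordinates of the vectors $p_i-p_j$ and
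$q-p_i$, and the distances from $q$ to the sides and altitudes. Then
$\int m_v(q)\,dv\lesssim h$. The coordinates of $q$ and of the $p_i$, and the coefficients of the
$\sigma_i$, have absolute value at most $e^{O(m_v(q))}$ at $v$.

Let $0<\gamma\le\eps/1000$ and $\rho=n^{-\gamma}$. For $c\in C$, let the \emph{cutoff} $M_v(c)$ be
the infimum of the $t>0$ such that each $(v,t)$-cell of $A$ or $B$ contains the values of at most a
$\rho^2$ fraction of the points on the circle $Z=c$. For $t<M_v(c)$, at least a $\rho^4/2$ fraction
of the edges on this circle have $a\sim a'$ or $b\sim b'$. So (\ref{eq:pair}) gives
\begin{equation} \label{eq:cut}
\int M_v(c)\,dv\lesssim h\rho^{-4}.
\end{equation}
For an edge $\xi$ define
$$
S_A(\xi)=\{\omega=(v,t): t>M_v(c),\ a\sim_\omega a'\},
$$
define $S_B(\xi)$ likewise, and put $S^+(\xi)=S_A(\xi)\cap S_B(\xi)$.

\begin{proposition} \label{prop:many}
For some $\gamma\in(0,\eps/1000]$, the average of $|S_A(\xi)|+|S_B(\xi)|$ over the edges is $\gtrsim1$.
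\end{proposition}

\begin{proof}
Assume that the average is negligible for every $\gamma$.

\emph{Potentials.} We use logarithmic potential theory on the complex plane at archimedean places
and on the Berkovich line at the others~\cite{BR,FRL}. For families $\mu=(\mu_v)$, $\nu=(\nu_v)$ of
compactly supported probability measures with continuous potentials, put
$\langle\mu,\nu\rangle=\int\!\iint\log|z-z'|_v\,d\mu_v\,d\nu_v\,dv$. At every place, a real
combination of such measures with total mass zero has nonnegative energy. Thus
$$
\|\mu-\nu\|^2:=2\langle\mu,\nu\rangle-\langle\mu,\mu\rangle-\langle\nu,\nu\rangle
$$
is nonnegative, and $\|\cdot\|$ obeys the triangle inequality. For $x\in\K$ and radii $r_v\le1$, almost
all equal to $1$, let $[x,r]$ be the family with potentials $\log\max(|z-x|_v,r_v)$. Then
$\langle[x,r],[x,r]\rangle=\int\log r_v\,dv$, and
$\langle[x,r],[x',r']\rangle\ge\int\log|x-x'|_v\,dv=0$ for $x\ne x'$.

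Let $\lambda^Y_{c,\gamma}$ be the average of $[Y(q),e^{-M(c)}]$ over the points $q\in P$ with
$Z(q)=c$, and define $\lambda^X_{c,\gamma}$ likewise. For any such $\lambda$, let $g_{\lambda,v}$ be its
potential at $v$, and let $g_\lambda=\int g_{\lambda,v}\,dv$. For an edge, the product formula gives
$$
\int\log\max(|b-b'|_v,e^{-M_v(c)})\,dv=\int(d_v(b,b')-M_v(c))_+\,dv\le h|S_B(\xi)| ,
$$
and the left side is at most $0$ if $b=b'$. So, for uniform $q\in P$ and some $\eta(\gamma)>0$,
\begin{equation} \label{eq:small}
\Ex\,g_\lambda(Y(q))\le n^{-\eta(\gamma)}h\quad\text{for }\lambda=\lambda^Y_{Z(q),\gamma},
\qquad\text{and likewise for } X .
\end{equation}

\emph{The effect of one reflection.} Choose $q_0\in P$ uniformly, put $c_0=Z(q_0)$, and choose $q$
uniformly among the points of $P$ with $Y(q)=Y(q_0)$. Then $q$ is uniform in $P$, and given $c_0$
its law has atoms $\lesssim|B||C|/n^2$. Let $\sigma$ be one of the three reflections. Let $\Gamma$ be
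the circle through $q$ about $p_3$ if $\sigma\in\{\sigma_1,\sigma_2\}$, and about $p_1$ if
$\sigma=\sigma_3$. Let $\pi$ be the law of $q$ given $c_0$ and $\Gamma$. By (\ref{eq:dense}),
$$
\Ex\sum_q\pi(q)^2\lesssim(|A|+|C|)\,|B||C|/n^2\lesssim n^{-2\eps/3}.
$$
Parametrize $\Gamma$ by an isotropic coordinate $z$ with origin at its center, so that $\sigma$ acts as
$z\mapsto\text{const}/z$. Put
$$
\mu=\sum_q\pi(q)[z(q),r(q)],\qquad r_v(q)=\exp\big(-C_0m_v(q)-M_v(c_0)-M_v(Z(q))\big).
$$
Here $C_0$ is a large constant, and the cutoffs are those for $\gamma_1=\eps/1000$, which dominate
those for smaller $\gamma$. We have $\int\log|z|_v\,d\mu_v=\Ex_\pi\log|z(q)|_v$, so the product
formula gives $\langle\sigma\mu,\sigma\mu\rangle=\langle\mu,\mu\rangle$.

Let $f$ be $X$ or $Y\circ\varphi$, where $\varphi$ is a product of at most $16$ reflections followed by
a translation $k\tau$, with $\tau\in\T$ and $0\le k\le n$ an integer. Let $\lambda$ be one of the above
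measures, attached to $c_0$ or (when $\Gamma$ is centered at $p_3$) to $\Gamma$. On $\Gamma$, either $f$
is constant or $f=uz+u'+u''/z$ with $uu''\ne0$. In the second case let $\nu=\frac12f^*\lambda$. Its
potential at $v$ is $\frac12\big(g_{\lambda,v}(f(z))+\log|z/u|_v\big)$, and
$\int\log|z|_v\,d\nu_v=\frac12\log|u''/u|_v$. On the open disc of radius $r_v(q)$ about $z(q)$, the
functions $g_{\lambda,v}\circ f$ and $g_{\lambda,v}\circ f\circ\sigma$ are constant if $v$ is finite,
and vary by $O(1/n)$ otherwise. Writing $e(f)=\Ex_\pi\,g_\lambda(f(q))$, we obtain
$$
2\langle\mu,\nu\rangle=e(f)+O(1/n),\qquad
2\langle\sigma\mu,\nu\rangle=e(f\circ\sigma)+O(1/n),\qquad
2\langle\nu,\nu\rangle=\langle\lambda,\lambda\rangle .
$$
Only the diagonal terms of $\langle\mu,\mu\rangle$ and $\langle\lambda,\lambda\rangle$ can be negative.
By (\ref{eq:cut}), and since $n/|C|\gtrsim n^{\eps/3}$,
$$
\|\mu-\nu\|^2\le e(f)+{\cal E},\quad \|\sigma\mu-\nu\|^2\le e(f\circ\sigma)+{\cal E},\quad
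\text{where}\quad{\cal E}=h\Big(n^{-\eps/4}+n^{\eps/4}\sum_q\pi(q)^2\Big).
$$
Note that $\Ex\,{\cal E}\le2hn^{-\eps/4}$.

First take $f=Y$ and $\lambda=\lambda^Y_{c_0,\gamma_1}$ if $\sigma\ne\sigma_2$, and take $f=X$ and
$\lambda=\lambda^X_{Z(q),\gamma_1}$ if $\sigma=\sigma_2$. Then $f\circ\sigma=f$. By (\ref{eq:small}) and
the triangle inequality, $D=\|\mu-\sigma\mu\|$ satisfies $\Ex D^2\le n^{-2\eta}h$ for some fixed
$\eta\in(0,1)$. For general $f$ and $\lambda$,
\begin{align*}
e(f\circ\sigma)-e(f)&=\|\sigma\mu-\nu\|^2-\|\mu-\nu\|^2+O(1/n)\\
&\le2D\sqrt{e(f)+{\cal E}}+D^2+O(1/n).
\end{align*}
The final bound also holds for constant $f$, since always $g_\lambda\ge-{\cal E}$. Now average over
$c_0$ and $\Gamma$. By the Cauchy--Schwarz inequality, as long as $\Ex\,g_\lambda(f(q))\le h$,
replacing $f$ by $f\circ\sigma$ increases this expectation by at most $O(n^{-\eta}h)$.

Put $L=\lfloor n^{\eta/2}\rfloor$, $\gamma_2=\min(\gamma_1,\eta/100)$, and
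$\lambda=\lambda^Y_{c_0,\gamma_2}$. Starting from (\ref{eq:small}) and taking at most $16L$ steps, we get
\begin{equation} \label{eq:transl}
\Ex\,g_\lambda(Y(q+k\tau))\le o(h)\qquad(\tau\in\T,\ 1\le k\le L).
\end{equation}

\emph{The effect of a translation.} Fix $q$, $\tau$, $c_0$, and $b\in B$, and let $M_v$ be the cutoff of
$c_0$ for $\gamma_2$. Factor $Y(q+k\tau)-b=(\tau\cdot\tau)(k-\vartheta_1)(k-\vartheta_2)$. Then
$\vartheta_1+\vartheta_2=-2x_\tau$, where $x_\tau=\tau\cdot(q-p_2)/(\tau\cdot\tau)\ne0$. With
$R_v=M_v+\log^+|\tau\cdot\tau|_v+\log^+|\vartheta_1|_v+\log^+|\vartheta_2|_v+\ell_v$ we have
$$
\max\big(|Y(q+k\tau)-b|_v,e^{-M_v}\big)\ge|\tau\cdot\tau|_v\prod_{i=1,2}\max\big(|k-\vartheta_i|_v,e^{-R_v}\big),
$$
and $\int R_v\,dv=o(h\sqrt L)$. Consider the average of $\log\max(|k-\vartheta_i|_v,e^{-R_v})$ over
$1\le k\le L$. At an archimedean place it is at least
$\max(\log L,\log^+|\vartheta_i|_v)-O(1)-R_v/L$. At a place over $p$, counting residue classes modulo
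powers of $p$ shows that it is at least
$$
\log^+|\vartheta_i|_v-\min\Big(\frac{\log p}{p-1},\frac{R_v}{p}\Big)-\frac{R_v}{L}.
$$
Since $\sum_{p\le\sqrt L}\frac{\log p}{p-1}=\frac12\log L+O(1)$, the integral over $v$ is at least
$\frac14\hgt(\vartheta_i)+\frac14\log L-O(1)-o(h)$. Comparing with (\ref{eq:transl}),
$$
\Ex\sum_{\tau\in\T}\hgt(x_\tau)+\log L\le o(h)+O(1).
$$
If $\theta$ is the angle between $\tau_i$ and $\tau_j$, then either $\cos\theta=-1$ or
$2+2\cos\theta=(x_{\tau_i}+x_{\tau_j})/x_{\tau_i+\tau_j}$. So the sines and cosines of the angles of the
triangle, then $p_2$ and the $\tau_i$, and finally $q$, are obtained from the $x_\tau$ by boundedly many
field operations and square roots. Hence $h=O(1+\sum_\tau\hgt(x_\tau))$ for every $q$. As $L\to\infty$,
this is a contradiction.
\end{proof}

From now on $\gamma$ is the value given by Proposition~\ref{prop:many}.

\subsection{Direct and reflected collisions}

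Everything in this subsection also holds with $p_1$ and $p_2$ interchanged. Use orthonormal coordinates
$(x,y)$ in which $p_2p_3$ is the $x$-axis and $p_1=(0,y_1)$. Then $\sigma_1(x,y)=(x,-y)$, and
\begin{equation} \label{eq:mirror}
X(\sigma_1q)-X(q)=4y_1y,\qquad x^2=X(q)-(y-y_1)^2 .
\end{equation}
On the circle $Z=c$, the coordinate $x$ is an affine function of $b=Y$, and $y^2=\Delta_c(b)$, where
$\Delta_c$ is a quadratic polynomial with roots $(\sqrt c\pm|p_2p_3|)^2$.

Call a mark $(v,t)\in S_B(\xi)$ \emph{clean} if
$$
m_v(q)\le\rho t\qquad\text{and}\qquad M_v(c)+\sqrt\rho\,t<t<d_v(b,b')-\sqrt\rho\,t .
$$
The unclean part of $S_B(\xi)$ has average measure $\lesssim\sqrt\rho$. Indeed, for a fixed $q$, the marks
that violate the first condition have measure $\lesssim1/\rho$, and each lies in $S_B(q,q')$ for at most a
$\rho^2$ fraction of the points $q'$. For any other unclean mark, $t\le2d_v(b,b')$, and $t$ is within
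$\sqrt\rho\,t$ of $M_v(c)$ or of $d_v(b,b')$.

At a clean mark, the values of $x$ and of $y^2$ at $q$ and $q'$ agree to depth $d_v(b,b')-O(\rho t)$,
while $\log|2y|_v=O(\rho t)$. So $q'$ agrees to depth $(1+\sqrt\rho-O(\rho))t$ with exactly one of $q$ and
$\sigma_1q$. In the first case the mark lies in $S^+(\xi)$. In the second case it does not, because
$d_v(a,a')=O(\rho t)$ by (\ref{eq:mirror}). Let $S^-(\xi)$ be the set of clean marks of the second kind.

For $W\in\Omega^j$, let $W^\circ$ be obtained by multiplying each $t$ in $W$ by $1-\sqrt\rho$.

\begin{proposition} \label{prop:predict}
Fix $W\in\Omega^j$, and consider the edges with $W\in S^-(\xi)^j$ for which $A_W(a)$ and $A_W(a')$ are two
given cells. On these edges the pair $(B_{W^\circ}(b),C_{W^\circ}(c))$ takes at most $2^j$ values.
\end{proposition}

\begin{proof}
Let $(v,t)$ be a mark of $W$. The two cells determine $X(q)$ and $X(\sigma_1q)$ to depth $t-O(\rho t)$.
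By (\ref{eq:mirror}) they determine $y$ and $x^2$ to such a depth, and hence also $x$ up to sign, since
$\log|2x|_v=O(\rho t)$. Each sign determines $b$ and $c$ to depth greater than $(1-\sqrt\rho)t$.
\end{proof}

We next encode the two kinds of collisions by signs that satisfy an exact inequality. A \emph{box} is an
open disc if $v$ is finite, and an open square of a translated dyadic grid if $v$ is archimedean. Two boxes
are nested or disjoint. For $q\in P$ with $Y(q)=b$ and $Z(q)=c$, let $D_v(q)$ be the largest box that
contains $b$, has diameter at most $e^{-M_v(c)}$, and carries a nowhere vanishing analytic square root of
$\Delta_c$. By the binomial series, $D_v(q)$ contains the open disc of radius $e^{-M_v(c)-O(m_v(q))}$ about
$b$. For this, at an archimedean place we translate the grid so that each of the $n$ values $Y(q)$ is at
relative distance at least $1/(10n)$ from the boundary of its square of the required size. A random
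translation does this with positive probability.

Let $G_D$ be the Green function of a box $D$, extended by zero; for a nonarchimedean disc of radius $r$ it is
$\log(r/|b-b'|_v)$. For an edge put $G_v(\xi)=G_{D_v(q)}(b,b')$. If this is nonzero, then $D_v(q)=D_v(q')$,
and we put $s_v(\xi)=1$ or $-1$ according as $y(q)$ and $y(q')$ are values of the same branch of
$\sqrt{\Delta_c}$ or not. Define a function on $\Omega$ by
$$
\chi_\xi(v,t)=s_v(\xi)\quad\text{if }\ d_v(b,b')-G_v(\xi)<t<d_v(b,b'),\qquad\chi_\xi(v,t)=0\quad\text{otherwise}.
$$
Comparing $D_v(q)$ with inner and outer discs about $b$, we see that $\chi_\xi$ vanishes outside $S_B(\xi)$,
and that at every clean mark it equals $1_{S^+(\xi)}-1_{S^-(\xi)}$. For two edges $\xi,\xi^*$ with the same
pair $(b,b')$, on circles $c\ne c^*$, put
$$
T(b,b';c,c^*)=T(\xi,\xi^*)=\int_\Omega\chi_\xi\chi_{\xi^*}
=\frac1h\int s_v(\xi)s_v(\xi^*)\min\big(G_v(\xi),G_v(\xi^*)\big)\,dv .
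$$
Put $T=0$ if $b=b'$ or $c=c^*$. We view $P$ as a bipartite graph on $B\times C$, so that $T$ is a function of
its four-cycles. For fixed $b,b'$, the matrix $T(b,b';\cdot,\cdot)$ is the off-diagonal part of a Gram matrix
whose diagonal entries are $\lesssim1$. In the other pair of indices the inequality is reversed.

\begin{proposition} \label{prop:hodge}
For $c\ne c^*$, every eigenvalue of the matrix $T(\cdot,\cdot;c,c^*)$, indexed by the common neighbors of $c$
and $c^*$, is at most $\rho^{-5}$.
\end{proposition}

\begin{proof}
The polynomial $\Delta_c\Delta_{c^*}$ is not a square, so $u^2=\Delta_c(b)\Delta_{c^*}(b)$ has a smooth
projective model $E$ of genus $0$ or $1$. A common neighbor $b$ comes from two points $q,q^*\in P$, and gives
two points $e_b^\pm=(b,\pm y(q)y(q^*))$ of $E$. Given real numbers $\alpha_b$, give $e_b^\pm$ the weight
$\pm\alpha_b$. Denote the weight of a point $e$ by $n_e$, so that $\sum n_e=0$.

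In genus $1$, let $\Lambda_v(e,e')$ be the local N\'eron height of $e-e'$. In genus $0$, let it be
$-\log|\zeta(e)-\zeta(e')|_v$, for a coordinate $\zeta$ that is finite at our points. On the diagonal put
$\Lambda_v(e,e)=\lim_{e'\to e}\big(\Lambda_v(e,e')+\log|b(e)-b(e')|_v\big)$. We use two standard facts
(see \cite[Chapter VI]{Si} and \cite{BP}).
\begin{enumerate}
\item[(i)] In genus $1$, $\int\Lambda_v(e,e')\,dv=\hat h(e-e')$, where the N\'eron--Tate height $\hat h$ is a
nonnegative quadratic form. In genus $0$ the integral vanishes. This includes the case $e=e'$, because
$12\Lambda_v(e,e)=\log|\theta|_v$ for a nonzero algebraic number $\theta$ independent of $v$.
\item[(ii)] On the complex or Berkovich curve, $\sum_en_e\Lambda_v(\cdot,e)$ is harmonic except for a
singularity $-n_e\log|b-b(e)|_v$ at each $e$.
\end{enumerate}
By (i), $\int\sum_{e,e'}n_en_{e'}\Lambda_v(e,e')\,dv\le0$.

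Fix $v$. By maximality, the boxes $D_v(q)\cap D_v(q^*)$ of different common neighbors are equal or disjoint.
Each lifts to two disjoint copies of itself in $E$. Let $G$ be the Green function of the union of these
copies, defined on the diagonal by the same limit as $\Lambda_v$. The function
$w_v=\sum_en_e(\Lambda_v(\cdot,e)-G(\cdot,e))$ is continuous on $E$ and harmonic in each copy. By (ii) it is a
potential of the measure $\sum n_e\varpi_e$, where $\varpi_e$ is the harmonic measure, seen from $e$, on the
boundary of the copy containing $e$. (At a finite place this is the unit mass at the single boundary point.)
By Green's formula, for which see \cite{Th} in the Berkovich case,
$$
\sum_{e,e'}n_en_{e'}\big(\Lambda_v(e,e')-G(e,e')\big)=\sum_en_ew_v(e)=\sum_en_e\int w_v\,d\varpi_e=\Dir(w_v),
$$
where $\Dir(w_v)\ge0$ is the normalized Dirichlet integral.

In $\sum n_en_{e'}G(e,e')$, an ordered pair $b\ne b'$ contributes
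$2\alpha_b\alpha_{b'}s_v(\xi)s_v(\xi^*)\min(G_v(\xi),G_v(\xi^*))$. Also
$G(e_b^\pm,e_b^\pm)\ge-M_v(c)-M_v(c^*)-O(m_v(q)+m_v(q^*))$. Integrating over $v$ gives
\begin{equation} \label{eq:hodge}
2h\sum_{b,b'}\alpha_b\alpha_{b'}T(b,b';c,c^*)+\int\Dir(w_v)\,dv
\lesssim\Big(h+\int(M_v(c)+M_v(c^*))\,dv\Big)\sum_b\alpha_b^2 .
\end{equation}
The proposition now follows from (\ref{eq:cut}).
\end{proof}

\begin{proposition} \label{prop:schur}
We have $\sum_{b,b',c,c^*}T(b,b';c,c^*)^4\lesssim\rho^{-20}n^{-\eps/2}\,QK_B$.
\end{proposition}

\begin{proof}
Put $U_{bb'}=\rho^5T(b,b';\cdot,\cdot)$ and $U_{cc^*}=-\rho^5T(\cdot,\cdot;c,c^*)$. These symmetric matrices
have zero diagonal, entries in $[-1,1]$, and eigenvalues at least $-1$. For each ordered triple of distinct
elements of $B$, and for each such triple in $C$, let $V$ be the entrywise product of the three matrices $U$
of its pairs, restricted to the common neighbors of the triple. By the Schur product theorem, applied to the
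matrices $I+U$, the eigenvalues of $V$ are at least $-1$.

The sum of $\tr V^3$ over the triples in $B$ is the sum, over all labeled copies of $K_{3,3}$, of the product
of $\rho^5T$ over the nine four-cycles of the copy. The sum over the triples in $C$ is the same with the sign
$(-1)^9$. So the total of all the traces $\tr V^3$ is zero. Since $x^2\le x^3+2$ for $x\ge-1$,
$$
\sum_V\tr V^2\le2\sum_V\dim V\lesssim n^3/N_-^2,
$$
where $N_-\le N_+$ are the numbers $|B|,|C|$ in increasing order.

Now take all the matrices $U_{bb'}$, or all the matrices $U_{cc^*}$, choosing a family whose total dimension is
$\approx n^2/N_+$. Let $J$ be the entrywise square of $I+U$, and let $F_i=\sum\tr J^i$ over this family. Each $J$
is positive semidefinite, so $F_2^2\le F_1F_3$. The terms of $F_3$ with three distinct indices add up to at most
$\sum_V\tr V^2$, and the others to at most $3F_2$. Since $F_1\approx n^2/N_+$, we get, by (\ref{eq:dense}),
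$$
\rho^{20}\sum T^4\le F_2\lesssim\frac{n^{5/2}}{N_-N_+^{1/2}}
=\frac{n^4}{|B|^2|C|^2}\left(\frac{N_-^2N_+^3}{n^3}\right)^{1/2}\lesssim n^{-\eps/2}QK_B .
$$
\end{proof}

Call an edge $\xi$ \emph{good} if the unclean part of $S_B(\xi)$ has measure at most $\rho^{1/4}$, if
$\sum_{\xi^*}T(\xi,\xi^*)^4\le n^{-\eps/4}K_B$, and if the same holds with $p_1$ and $p_2$ interchanged. All but
a negligible fraction of the edges are good.

\begin{proposition} \label{prop:flip}
Fix $j$. Let $U$ be a set of at least $n^{-\eps/8}K_B$ good edges with the same pair $(b,b')$, and let
$\W\subseteq\Omega^j$ be measurable. Then the averages over $\xi\in U$ of $|\W\cap S^+(\xi)^j|$ and of
$|\W\cap S^-(\xi)^j|$ differ by a negligible amount, uniformly in $U$ and $\W$.
\end{proposition}

\begin{proof}
Up to a function of negligible $L^1$-norm, $1_{S^+(\xi)^j}-1_{S^-(\xi)^j}$ equals the telescoping sum
$$
\sum_{i=1}^jf_{i,\xi},\qquad
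f_{i,\xi}=1_{S^-(\xi)^{i-1}}\otimes\chi_\xi\otimes1_{S^+(\xi)^{j-i}} .
$$
For $\xi\ne\xi^*$ we have $|\int f_{i,\xi}f_{i,\xi^*}|\lesssim|T(\xi,\xi^*)|$. By H\"older's inequality, the average
of $f_{i,\xi}$ over $U$ has squared $L^2$-norm $\lesssim n^{-\eps/32}+1/|U|$. It is supported on
$\{\omega:b\sim_\omega b'\}^j$, which has measure $\lesssim1$, so its $L^1$-norm is negligible.
\end{proof}

By Proposition~\ref{prop:many}, one of $|S_A|$ and $|S_B|$, say the latter, has average $\gtrsim1$. The pairs $(b,b')$
with fewer than $n^{-\eps/8}K_B$ good edges account for a negligible fraction of the edges. Applying
Proposition~\ref{prop:flip} with $j=1$ to the other pairs, we conclude that
\begin{equation} \label{eq:plus}
\Ex_\xi\,|S^+(\xi)|\gtrsim1 .
\end{equation}

\subsection{A denser subconfiguration}

A \emph{flag} is a pair $(\xi,W)$ with $W\in\Omega^j$. We measure sets of flags by the product of the uniform
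probability on edges and the measure on $\Omega^j$. A flag is \emph{direct} if $W\in S^+(\xi)^j$, and its
\emph{size} is $|A_W(a)|\,|B_W(b)|$. By (\ref{eq:plus}), the direct flags have measure $\approx1$ for each $j$.

Let $s_0\in[0,2]$ be the infimum of the $s$ such that, for some $j$, the direct flags of size at most $n^s$ have
measure $\gtrsim1$. Put $\delta=\gamma/100$. By dyadic pigeonholing there are a fixed $j$, numbers $\alpha,\beta$ with
$\alpha|A|\cdot\beta|B|\le n^{s_0+\delta}$, and a set $\F$ of direct flags with good edges, of measure $\gtrsim1$, on which
$$
\alpha|A|\le|A_W(a)|<2\alpha|A|,\qquad\beta|B|\le|B_W(b)|<2\beta|B| .
$$
By symmetry we may assume $\beta\le\alpha$. The choice of $s_0$ gives:
\begin{equation} \label{eq:stable}
\text{the direct flags with $2j$ marks and size at most $2n^{-3\delta}\alpha\beta|A||B|$ have negligible measure.}
\end{equation}

Call $W$ \emph{narrow} for $b$ if $|B_{W^\circ}(b)|\le4\beta|B|$. We may assume that $W$ is narrow for $b$ in every
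flag of $\F$. Indeed, $S=\{\omega:b\sim_\omega b'\}^j$ is mapped into itself by $W\mapsto W^\circ$, so
$$
\int_S\log|B_{W^\circ}(b)|\,dW\le(1-\sqrt\rho)^{-j}\int_S\log|B_W(b)|\,dW .
$$
As $B_{W^\circ}(b)\supseteq B_W(b)$, the $W\in S$ with $|B_{W^\circ}(b)|>2|B_W(b)|$ have measure $\lesssim\sqrt\rho$.

\begin{proposition} \label{prop:large}
We have $\beta|B|\gtrsim n^{-2\delta}K_A$.
\end{proposition}

\begin{proof}
For some $\theta\gtrsim1$, there are $\gtrsim Q$ edges $\xi$ with $|\{W:(\xi,W)\in\F\}|\ge\theta$. Form a bipartite
graph in which such an edge joins the vertex $(a,a')$, of weight $|A|^{-2}$, to the vertex $(b,b')$, of weight
$|B|^{-2}$. Choose a subgraph $H$ that maximizes $e/w^{1+\delta}$, where $e$ is its number of edges and $w$ its
total weight. Comparison with the whole graph gives $e/w\gtrsim Qw^\delta\ge Qn^{-2\delta}$. Comparison with $H$ minus
a vertex shows that each degree is at least $e/w$ times the weight of the vertex. So the degrees on the two sides of
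$H$ are $\gtrsim n^{-2\delta}K_A$ and $\gtrsim n^{-2\delta}K_B$.

For $W\in\Omega^j$, let $\phi(W)$ be the fraction of the weight of $H$ carried by the vertices whose two entries lie
in one $W$-cell. Then $\int\phi\lesssim1$, by (\ref{eq:pair}). By maximality, at most $\phi(W)^{1+\delta}e$ edges of $H$
have $(\xi,W)\in\F$. The integral over $W$ of the number of these edges is at least $\theta e$. Hence, for a suitable
$\theta'\gtrsim1$, at least $\theta e/2$ of it comes from $\Omega'=\{W:\phi(W)\ge\theta'\}$. Note that $|\Omega'|\lesssim1$.

Apply Proposition~\ref{prop:flip} to the edges of $H$ at each vertex $(b,b')$, with $\W$ the set of $W\in\Omega'$ that
are narrow for $b$. This gives $\sum_{\xi\in H}|\W\cap S^-(\xi)^j|\gtrsim e$. So a single $W$ is narrow for $b$ and lies
in $S^-(\xi)^j$ for $\gtrsim e$ edges of $H$. Some vertex $(a,a')$ is incident to $\gtrsim n^{-2\delta}K_A$ of them. These
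edges have distinct values $b$. By Proposition~\ref{prop:predict}, those values lie in at most $2^j$ cells, each of size
at most $4\beta|B|$.
\end{proof}

In particular, by (\ref{eq:dense}), both $\beta|B|$ and $\alpha|A|\ge\beta|A|$ exceed $n^{\eps/2}$. This justifies the uses
of (\ref{eq:cell}) below.

\begin{proposition} \label{prop:mixed}
There is a set $\M$ of flags $(\xi,V)$, with $V=(W,W')\in\Omega^j\times\Omega^j$, of measure $\gtrsim1$, on which
\begin{enumerate}
\item[(i)] $(\xi,W)\in\F$ and $W'\in S^-(\xi)^j$;
\item[(ii)] $W'$ is narrow for $b$, and $|B_V(b)|\ge n^{-3\delta}\beta|B|$;
\item[(iii)] $|A_V(a)|\ge n^{-3\delta}\alpha|A|$ and $|A_V(a')|\ge n^{-3\delta}\alpha|A|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Cauchy--Schwarz inequality, the flags with $(\xi,W),(\xi,W')\in\F$ have measure $\gtrsim1$. By (\ref{eq:stable}), all
but a negligible part of them satisfy (ii). For each $(b,b',W)$, let $U$ be the set of edges over $(b,b')$ with
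$(\xi,W)\in\F$. By (\ref{eq:pair}), the sets $U$ with $|U|<n^{-\eps/8}K_B$ contribute negligibly. To the others apply
Proposition~\ref{prop:flip}, with $\W$ the set of $W'$ satisfying (ii). Thus the flags satisfying (i) and (ii) have
measure $\gtrsim1$.

It remains to show that (iii) fails on a negligible part of them. We treat $a$; the argument for $a'$ is the same. For
fixed $V$, consider the bipartite graph of the pairs $(q,q')$ that satisfy (i), (ii), and
$|A_V(a)|<n^{-3\delta}\alpha|A|$. Let $r(q)$ and $r'(q')$ be its degrees. Let $k(q)$ be the number of points of $P$,
including $q$, that have the same value of $Z$ as $q$ and the same $V$-cells of $X$ and $Y$.

All neighbors of a point in this graph have the same $V$-cells. For $W$, and for the $Y$-values, this is clear. At a
mark $(v,t)$ of $W'$, their $X$-values agree to depth greater than $t$, because they are all close to the mirror image
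of the given point. Hence $r'(q')\le k(q)$ and $r(q)\le k(q')$ for every pair in the graph. The number of pairs is
therefore at most
$$
\Big(\sum_{(q,q')}\frac{r'(q')}{r(q)}\Big)^{1/2}\Big(\sum_{(q,q')}\frac{r(q)}{r'(q')}\Big)^{1/2}
\le\Big(\sum_qk(q)\Big)^{1/2}\Big(\sum_{q'}k(q')\Big)^{1/2},
$$
where the last two sums run over the nonisolated vertices.

Integrate each of these two sums over $V$, divide by $Q$, and write $k=(k-1)+1$. The terms $k-1$ count direct flags. They
contribute $\lesssim1$ to the second sum, and a negligible amount to the first, by (\ref{eq:stable}). By (ii),
(\ref{eq:cell}), Proposition~\ref{prop:large}, and (\ref{eq:dense}), the terms $1$ contribute
$$
\lesssim\frac{n^{1+3\delta}}{\beta Q}\lesssim n^{5\delta}\,\frac{|A|^2|B||C|^2}{n^3}\lesssim n^{5\delta-\eps}.
$$
The Cauchy--Schwarz inequality in $V$ completes the proof.
\end{proof}

We can now finish the proof of Proposition~\ref{prop:level}. Define the \emph{block} of a flag in $\M$ to be
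$$
\big(V,\ A_V(a),\ A_V(a'),\ B_{(W')^\circ}(b),\ C_{(W')^\circ}(c)\big).
$$
We sum over blocks by counting them for fixed $V$ and integrating over $V$. By (iii) and (\ref{eq:cell}), the possible
pairs $(V,A_V(a))$ have total measure $\lesssim n^{6\delta}\alpha^{-2}$. The cell $A_V(a')$ lies in $A_W(a)$, so it has at
most $2n^{3\delta}$ choices. By Proposition~\ref{prop:predict}, the last two cells then have at most $2^j$ choices. So
the blocks have total measure $\lesssim n^{9\delta}\alpha^{-2}$.

For a block, let $Q_Z$ be its number of edges, let $P'$ be the set of their endpoints, and let $Q_X$ be the number of
ordered pairs of distinct points of $P'$ with equal $X$-values. The sum of $Q_Z$ over the blocks is $\gtrsim Q$. We claim
that the sum of $Q_X$ is $\lesssim n^{6\delta}n^2/|A|$. To see this, fix two points of $P$ with equal $X$-values. Their
$Z$-values differ, so by (\ref{eq:pair}) they can both lie in $P'$ only for a set of $W'$ of measure $\lesssim1$. Given
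$W'$, condition (ii) and (\ref{eq:cell}), applied inside the narrow cell, confine $W$ to a set of measure
$\lesssim n^{3\delta}$. Given $V$, there remain $O(n^{3\delta})$ blocks. This proves the claim.

Consequently some block satisfies $Q_Z/Q\gtrsim n^{-9\delta}(\alpha^2+Q_X|A|/n^2)$. Classify the circles about $p_3$
dyadically by their numbers of points of $P'$. One class, consisting of $\zeta|C|$ circles that carry a set
$P''\subseteq P'$, has $|P''|^2/(\zeta|C|)\gtrsim Q_Z$. That is,
\begin{equation} \label{eq:block}
|P''|^2\gtrsim n^{-9\delta}\zeta\,\big(\alpha^2n^2+Q_X|A|\big).
\end{equation}
Moreover $|X(P'')|\le2\alpha|A|$ and $|Y(P'')|\le4\beta|B|\le4\alpha|B|$.

The first term of (\ref{eq:block}) gives $|P''|\gtrsim n^{1-5\delta}\alpha\sqrt\zeta$. Since $\zeta\ge1/|C|$,
(\ref{eq:dense}) implies $|P''|\ge4\alpha|A|$, and so $Q_X\ge|P''|^2/(4\alpha|A|)$. The second term now gives
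$\zeta\lesssim n^{9\delta}\alpha$. Hence
$$
\frac{\Psi(P'')}{\Psi(P)}\gtrsim\frac{n^{-15\delta}\alpha^3\zeta^{3/2}}{\alpha^2\zeta^2\cdot n^{9\delta}\alpha}
=n^{-24\delta}\zeta^{-1/2}.
$$
By (\ref{eq:ext}), $\zeta\gtrsim n^{-48\delta}$. Then $\alpha\gtrsim n^{-57\delta}$ and $|P''|\gtrsim n^{1-86\delta}$.

On the other hand, let $(v,t)$ be a mark of $W$. The set $X(P'')$ lies in one $(v,t)$-cell, and $t>M_v(c)$ for every
$c\in Z(P'')$. So $P''$ contains at most a $\rho^2$ fraction of each circle about $p_3$, and
$|P''|\le\rho^2n=n^{1-200\delta}$. This contradiction proves Proposition~\ref{prop:level}.

\subsection{Points of different heights}

Let $P$ be any reduced set, let $P_i=\{q\in P:2^i\le h(q)<2^{i+1}\}$, and let $\eta>0$ be a small absolute constant. There
are $O(1)$ nonempty classes with $\eta2^i\le1+\hgt(p_2)$, and by Proposition~\ref{prop:level} each has
$O(\kappa^{5/3+\eps})$ points.

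In any other class, call a value of $X$, $Y$, or $Z$ \emph{low} if its height is at most $\eta2^i$. A point is an isolated
intersection of any two of its three circles, so it has at most one low value. Let $\kappa_i$ be the number of values on
$P_i$ that are not low. Their heights are $\Theta(2^i)$, so $\sum_i\kappa_i=O(\kappa)$. By Proposition~\ref{prop:level},
$O(\kappa_i^{5/3+\eps})$ points of $P_i$ have no low value.

Consider next the points of $P_i$ at which, say, $Z$ is low, as a bipartite graph on $A\times B$. We claim that it has no
$K_{3,5}$. Suppose that points $q_{kl}$, for $k\le3$ and $l\le5$, have values $(a_k,b_l,c_{kl})$. Fix the $c_{kl}$, and regard
the $q_{kl}$, $a_k$, $b_l$ as complex unknowns. The resulting system has coefficients of height $O(\eta2^i)$, so our
solution is not isolated, and there is a sequence of solutions tending to infinity. When a point tends to infinity on a fixed
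complex circle about $p_3$, one isotropic coordinate tends to infinity and the other to $0$. Then $X,Y\to\infty$ and
$$
X=\lambda Y+(1-\lambda)Z+\mu+o(1),
$$
where $(\lambda,\mu)$ is one of two conjugate pairs that depend only on the triangle. Here $\lambda$ is the ratio of
corresponding isotropic coordinates of $p_1-p_3$ and $p_2-p_3$, so it is not real.

It follows that all fifteen points tend to infinity, and along a subsequence each has a fixed $\lambda$. Two of
$q_{11},q_{21},q_{31}$, say the first two, have the same $\lambda$, so $a_1/a_2\to1$. Then $q_{1l}$ and $q_{2l}$ have the same
$\lambda=\lambda_l$ for every $l$, and $a_1-a_2\to(1-\lambda_l)(c_{1l}-c_{2l})$. Thus $c_{1l}-c_{2l}$ takes at most two values.
Now return to the real points. Since $X-Z$ and $Y-Z$ are affine coordinates, the nonzero vector $d=q_{1l}-q_{2l}$ takes at
most two values. Given $d$, the point $q_{1l}$ lies on the circle $X=a_1$ and on the line $Y(q)=Y(q-d)$. This allows only
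four values of $l$, and proves the claim.

By the K\H ov\'ari--S\'os--Tur\'an theorem~\cite{KST}, $O(\kappa_i^{5/3})$ points of $P_i$ have a low value. Summing over $i$
gives $|P|=O(\kappa^{5/3+\eps})$, and our main result follows.

\begin{theorem} \label{thm:main}
For every $\eps>0$ there is $c_\eps>0$ such that any three noncollinear points in the plane determine at least
$c_\eps n^{3/5-\eps}$ distinct distances to any $n$ other points.
\end{theorem}

\noindent{\bf Remark.}
For a collinear triple the three reflections coincide and preserve $X$, $Y$, and $Z$. There is then no translation to use in
Proposition~\ref{prop:many}, and (\ref{eq:mirror}) says nothing about $y$. This is consistent with the example of Elekes and
Szab\'o.

\section{Distances to points of moderate height} \label{sec:mod}

So far we have discarded the Dirichlet integrals in (\ref{eq:hodge}). When the heights are small, they lead to a
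contradiction at a lower density. In this section the triangle is fixed and algebraic, and constants may depend on it.

Let $\eps>0$ be small, and suppose that there is a sequence of sets of algebraic points with $n\to\infty$,
$h=\max_qh(q)\lesssim1$, and $\kappa\le n^{2/3-\eps}$. Make each set reduced, and pass to a subset that maximizes
$|P|^2/\kappa^3$. Its size is at least a fixed power of the original one. Regularize the circles as before. We then have
$$
h\lesssim1,\qquad\kappa^3\lesssim n^{2-3\eps},\qquad
|P'|/n\lesssim(\kappa(P')/\kappa)^{3/2}\quad\text{for all }P'\subseteq P .
$$

Put $\gamma=\eps/2$. The derivation of (\ref{eq:hodge}) uses only an upper bound on the heights, and is valid for any nonnegative
cutoffs that vanish at almost all places. Take $M_v(c)=n^{2\gamma}$ at archimedean places and $0$ elsewhere, take all
$\alpha_b=1$, and sum over $c\ne c^*$. Since $T(b,b';\cdot,\cdot)$ is the off-diagonal part of a Gram matrix,
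$\sum T\ge-n^{o(1)}Q$. Hence
$$
\int\sum_{c\ne c^*}\Dir(w_v)\,dv\lesssim n^{2+2\gamma}\big(|B|^{-1}+|C|^{-1}\big).
$$
There are two analogous bounds, for the other pairs among $p_1,p_2,p_3$. By Markov's inequality we can fix an archimedean
place $v$ at which all three integrands obey these bounds and $\Ex_qm_v(q)\lesssim1$. We use $v$ to regard $P$ as a subset of
${\mathbb C}^2$.

Consider functions $\phi=\psi_1(f_1)\psi_2(f_2)$ on ${\mathbb C}^2$, where $\psi_1,\psi_2$ are fixed smooth functions from the
Riemann sphere to $[0,1]$, and $f_1,f_2$ are polynomials of degree at most $2$ with coefficients at most $\exp(O(n^\gamma))$ in
modulus. We claim that, for uniform $q\in P$,
\begin{equation} \label{eq:inv}
|\Ex\,\phi(q)-\Ex\,\phi(\sigma_iq)|\le n^{-\gamma/3}\qquad(i=1,2,3).
\end{equation}
By symmetry take $i=1$, and put $F=\phi-\phi\circ\sigma_1$. Let $q,q^*$ be complex points of the circles $Z=c$, $Z=c^*$ with the
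same value of $Y$. As $F$ is odd in $y$, the product $F(q)F(q^*)$ defines a continuous function $\Phi$ on the curve $E$, odd in $u$.
By conformal invariance, $\Dir(\Phi)=O(1)$. So Green's formula gives
$\sum_en_e\int\Phi\,d\varpi_e=O(\Dir(w_v)^{1/2})$. The boxes have diameter at most $\exp(-n^{2\gamma})$, so
$\int\Phi\,d\varpi_e=\Phi(e)+O(1/n)$ whenever the two points of $P$ that define $e$ have $m_v\le n^\gamma$. This fails for a
fraction $\lesssim n^{-\gamma}$ of the points. Summing over $c\ne c^*$, and adding the terms with $c=c^*$,
$$
\sum_{b\in B}\Big(\sum_{q\in P,\ Y(q)=b}F(q)\Big)^2\lesssim
n+\frac{n^{2-\gamma}}{|B|}+|C|\,n^{1+\gamma}\big(|B|^{-1}+|C|^{-1}\big)^{1/2}.
$$
By the Cauchy--Schwarz inequality, $(\Ex F)^2\lesssim\kappa/n+n^{-\gamma}+n^{\gamma-1}\kappa^{3/2}\lesssim n^{-\gamma}$. This proves
(\ref{eq:inv}).

Since $\Ex\,m_v(q)\lesssim1$, there is $R\ge1$, with $\log R\lesssim1$, such that $\gtrsim n$ points satisfy
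$R\le1+\|q\|<2R$. At these points $X-Y$ and $Z-Y$ are $O(R)$. Split them into sets $P_s$ according to the square that contains
$Y(q)$ in a grid of side $R$. Then $\sum_s\kappa(P_s)=O(\kappa)$, so $\sum_s(|P_s|/n)^{2/3}\lesssim1$. Hence some $P_s$ has
$\gtrsim n$ points. Let $b_0$ be the center of its square.

If $R$ exceeds a suitable constant, then for some $\tau\in\T$ a fixed fraction of $P_s$ has $|\tau\cdot(q-p_2)|=\Theta(R)$. Put
$$
\phi(q)=\psi_1\big((Y(q)-b_0)/R\big)\,\psi_2\big(\tau\cdot(q-p_2)/R\big),
$$
with $\psi_1$ supported in a fixed disc and $\psi_2$ in a fixed annulus about $0$, chosen so that $\phi=1$ at these points. If $R$
is bounded, take any $\tau\in\T$ and $\psi_2=1$. In both cases $\Ex\,\phi\gtrsim1$.

For every $q\in{\mathbb C}^2$, only $O(1)$ integers $k$ have $\phi(q+k\tau)\ne0$. For bounded $R$ this holds because $Y(q+k\tau)$ is
quadratic in $k$ with a fixed leading coefficient. For large $R$ we may assume that $\phi(q)\ne0$, and then such a $k$ satisfies
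$|k|\,|k+2x_\tau|=O(R)$, where $x_\tau=\tau\cdot(q-p_2)/(\tau\cdot\tau)$ has modulus $\Theta(R)$. Now apply (\ref{eq:inv}) at most
$16L$ times, where $L=\lfloor n^{\gamma/6}\rfloor$. This gives
$$
\Ex\,\phi(q)\le\frac1L\sum_{k=1}^L\Ex\,\phi(q+k\tau)+16Ln^{-\gamma/3}=O(n^{-\gamma/6}),
$$
a contradiction. So no such sequence exists, which proves the following.

\begin{theorem} \label{thm:mod}
Let $p_1,p_2,p_3$ be noncollinear points with algebraic coordinates, and let $\eps>0$. There are $c,\delta>0$ such that
$p_1,p_2,p_3$ determine at least $cn^{2/3-\eps}$ distinct distances to any $n$ points whose coordinates are real algebraic
numbers, of arbitrary degree, with logarithmic height at most $n^\delta$.
\end{theorem}

\section{Discussion}

The natural next goal is the exponent $2/3$ for all point sets. We have not been able to remove the height restriction from
Theorem~\ref{thm:mod}. The archimedean places contribute a gain of bounded size to (\ref{eq:hodge}), while the diagonal terms
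grow with the height, and we know of no polynomial bound on the height needed to realize a given pattern of distances.

In Section~\ref{sec:main}, the full strength of the assumption $n\ge\kappa^{5/3+\eps}$ is used twice: in
Proposition~\ref{prop:schur}, and in the last estimate of Proposition~\ref{prop:mixed}. The first use appears to be the serious
one. Below that density the graph on $B\times C$ need not contain any $K_{3,3}$, and we do not know how to play the two
semidefiniteness properties of $T$ against each other.

We do not suggest that $2/3$ is the true exponent. The integer grid gives $O(n/\sqrt{\log n})$ distances, and Pohoata's
construction for the Elekes--R\'onyai problem~\cite{Po} shows that number fields of large degree can do polynomially better
than the integers in questions of this kind.

Finally, steps (b) and (c) rely mainly on the fact that the equation relating $X$, $Y$, $Z$ is quadratic in each variable, with
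a discriminant that is not a product of functions of one variable. Step (a) uses the geometry of the triangle more heavily.
It would be interesting to know for which other polynomials the bound $O(\kappa^{5/3+\eps})$ holds in the Elekes--Szab\'o problem.

\end{document}
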